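\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand\R{{\mathbf{R}}}
\newcommand\C{{\mathbf{C}}}
\newcommand\Z{{\mathbf{Z}}}
\newcommand\M{{\operatorname{M}}}
\newcommand\E{{\operatorname{E}}}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\eps{{\varepsilon}}
\newcommand\dist{{\operatorname{dist}}}
\newcommand\inn{{\mathrm{in}}}
\newcommand\out{{\mathrm{out}}}

\theoremstyle{plain}
  \newtheorem{theorem}[subsection]{Theorem}
  \newtheorem{proposition}[subsection]{Proposition}
  \newtheorem{lemma}[subsection]{Lemma}
  \newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
  \newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[Soliton resolution for NLS with explicit potentials]{Soliton resolution for defocusing non-linear Schr\"odinger equations with explicit compactly supported potentials}
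\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for an explicit class of defocusing Schr\"odinger equations $iu_t+\Delta u=F(u)+Vu$ with $V\in C_0^\infty(\R^d)$ and $5\le d\le 7$. Every finite energy solution, of any size and with no symmetry, converges in $H^1$ to the compact set of nonlinear bound states once a free wave is subtracted. The nonlinearity is an energy-subcritical power, modified near $u=0$. The potential is an \emph{arbitrary} well $V_0$, which may have any number of bound states, plus a small distant bump given by a closed formula. One bump serves for all $V_0$ in a bounded set, so there is no genericity assumption, spectral condition or Fermi golden rule. The main step is a Liouville theorem for almost periodic solutions, proved by a nonlinear version of the principle that corners always scatter.
\end{abstract}

\maketitle

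\section{Introduction}

This paper concerns the long-time behaviour of arbitrary finite energy solutions to the non-linear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
iu_t+\Delta u=F(u)+Vu,\qquad F(z)=f(|z|^2)z,
\end{equation}
in dimensions $5\le d\le7$, with a real potential $V\in C_0^\infty(\R^d)$. We fix an energy-subcritical exponent $1<p<1+\frac4{d-2}$, and assume that $f:[0,\infty)\to[0,\infty)$ is smooth, non-decreasing, and obeys
\begin{align}
&f(s)\sim s^{\frac{p-1}2},\quad |f^{(k)}(s)|\lesssim_k s^{\frac{p-1}2-k}&&\hbox{for large } s,\label{f-large}\\
&f(s)=c_0((1+s)^q-1)&&\hbox{for small } s,\label{f-small}
\end{align}
where $c_0>0$, $0<q<1$ and $2/q\notin\Z$. One example is $f(s)=(1+s)^{(p-1)/2}-1$ when $\frac4{p-1}\notin\Z$. For every $p$ as above and every $\delta>0$ there is also an example with $F(z)=|z|^{p-1}z$ for all $|z|\ge\delta$.

The equation is globally well-posed in the energy space $H:=H^1(\R^d)$, with uniqueness in $L^\infty_tH$; see \cite{caz}. The \emph{mass} and \emph{energy}
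$$\M(u):=\int_{\R^d}|u|^2\,dx,\qquad \E(u):=\frac12\int_{\R^d}\Big(|\nabla u|^2+V|u|^2+\int_0^{|u|^2}f(s)\,ds\Big)dx$$
are conserved and together control the $H$ norm. A \emph{nonlinear bound state} is a function $Q\in H$, possibly zero, such that
$$-\omega Q+\Delta Q=F(Q)+VQ$$
for some $\omega\in\R$, so that $e^{i\omega t}Q$ solves \eqref{nls}. We write $K_V$ for the set of these states. They bifurcate from the eigenvalues of $-\Delta+V$ \cite{rose}, so a deep well has many branches of them. The \emph{soliton resolution conjecture} predicts that bound states and radiation are all that survive as $t\to+\infty$.

For the pure power nonlinearity, spherically symmetric data and $d\ge11$, Tao \cite{tao-global}, building on \cite{tao-local}, showed that the non-radiative part of every solution approaches a single compact set of almost periodic orbits. He left open whether these orbits are bound states, and asked whether this could be decided for specific equations, perhaps with computer assistance. Later large data results also separate a free wave from a localised or weakly localised remainder, without identifying the remainder; see \cite{liu-soffer}, \cite{soffer-wu}, \cite{jia}, and the discussion in \cite{hjw}. For small data the remainder has been identified under non-resonance and Fermi golden rule hypotheses \cite{tsai-yau}, \cite{sw}, \cite{cm}, through a damping mechanism going back to \cite{sigal}. Large data resolution is known in settings with additional structure, such as complete integrability \cite{bjm}, self-duality \cite{kko}, or the channels of energy of the radial wave equation \cite{jlx}.

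We shall obtain the resolution for \eqref{nls} when $V$ has, far from the rest of its support, a small feature of the following shape. Write $x=(x_1,x')\in\R\times\R^{d-1}$.

\begin{definition}[Horn]\label{horn-def}
Let $\alpha_2,\dots,\alpha_d>1$ be such that $1,\alpha_2,\dots,\alpha_d$ are linearly independent over the rationals (for instance, square roots of distinct primes). Put $\gamma(y):=(y^{\alpha_2},\dots,y^{\alpha_d})$, and let $\varphi\in C_0^\infty(\R^{d-1})$ be non-negative and non-zero. A \emph{horn} is a real function $W\in C_0^\infty(\R^d)$ which vanishes for $x_1\ge0$ and, for some $y_0>0$, satisfies
$$W(-y,x')=\exp(-e^{1/y})\,\varphi\big(e^{2/y}(x'-\gamma(y))\big)\qquad\hbox{for }0<y<y_0.$$
\end{definition}

Thus a horn is a bump function whose support ends in a thin curved spike. Our main result is the following.

\begin{theorem}[Soliton resolution]\label{main-thm}
Let $d,F$ be as above, let $W$ be a horn, and let $\mathcal B$ be a bounded set of real functions in $C_0^\infty(\R^d)$. Then there is $L_0\geq1$ such that the following holds for every potential
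\begin{equation}\label{V-def}
V(x)=V_0(x)+\eps W(x-Le_1),\qquad V_0\in\mathcal B,\quad L\ge L_0,\quad 0<|\eps|\le e^{-L}.
\end{equation}
The set $K_V$ is compact in $H$, and for every solution $u\in C^0_tH$ of \eqref{nls} there is $u_+\in H$ such that
$$\dist_H(u(t)-e^{it\Delta}u_+,K_V)\to0\quad\hbox{as }t\to+\infty.$$
All limit points of $u(t)-e^{it\Delta}u_+$ have mass $\M(u)-\M(u_+)$ and energy $\E(u)-\frac12\|\nabla u_+\|_2^2$.
\end{theorem}

There is no exceptional set of data or of wells. The well $V_0$ may be deep and trapping, its eigenvalues may be multiple or resonant, and its Fermi golden rule coefficients may vanish. Once the horn is in place, no tuning of $V_0$ within $\mathcal B$ can produce a breather. On the other hand, the theorem does not settle the question of \cite{tao-global} in full. It needs $\eps\ne0$, the condition \eqref{f-small} and $d\le7$, and it gives convergence to a set of bound states rather than to a single orbit. We discuss these points in Section \ref{remarks-sec}.

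We now outline the proof. In Section \ref{reduction-sec} we adapt the double Duhamel and virial arguments of \cite{tao-local}, \cite{tao-global} to reduce to a Liouville theorem for solutions which radiate in neither time direction. For such a solution we use the retarded Duhamel formula for $u$ and the advanced one for $\overline u$, in the manner of Feynman boundary conditions. Both formulae then involve only the kernels $e^{i|x-y|^2/4s}$ with $s>0$. A product of such kernels is another one, centred at a convex combination of the original centres. In Section \ref{chirp-sec} this lets us replace the nonlinearity, which acts on all of space, by an equivalent source in a compact convex set.

The tip of the horn is an extreme point of that set. In Section \ref{horn-sec} we test the equivalent source against complex exponentials which single out the tip. This idea comes from the theorem of Bl{\aa}sten, P\"aiv\"arinta and Sylvester that corners always scatter \cite{bps}, and from its versions for sources \cite{blasten}, \cite{bl}. The shape of the horn is chosen to make the nonlinear terms negligible to infinite order. We conclude that, far from the origin, $u$ contains no positive energies.

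It remains to pass from a half-line of frequencies to a single frequency. This two-step scheme is that of Komech and Komech \cite{kk}, who treated a Klein--Gordon field with a point nonlinearity by means of the Titchmarsh convolution theorem. Our spectrum is unbounded, and we use instead a monodromy argument in complex time (Section \ref{modulus-sec}) and a comparison of spatial decay rates (Section \ref{phase-sec}).

\subsection{Notation}
We write $A\lesssim B$ or $A=O(B)$ for $|A|\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$. Constants may depend on $d,F,W,\mathcal B$. We abbreviate $\|\ \|_{L^r(\R^d)}$ as $\|\ \|_r$, and put $G:=F(u)+Vu$ and $D_t:=-i\partial_t$. The \emph{spectrum} of a bounded function of $t$ is the support of its Fourier transform, normalised so that $e^{i\sigma t}$ has spectrum $\{\sigma\}$.

\section{Reduction to a Liouville theorem}\label{reduction-sec}

In this section $V$ may be any real Schwartz function. Fix $b$ slightly larger than $\frac{2d}{d+4}$ and define $b_*$ by $\frac1b=\frac12+\frac1{b_*}$, so that $b_*$ is slightly larger than $\frac d2$. Since $|F'(z)|\lesssim\min(|z|^2,|z|^{p-1})$, there is $2<r_0<\frac{2d}{d-2}$ with
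\begin{equation}\label{Fprime}
|F'(z)|^2+|F'(z)|^{b_*}\lesssim|z|^{r_0},
\end{equation}
and the same bound holds with $f(|z|^2)$ in place of $F'(z)$. Hence $G$ and $\nabla G$ are bounded in $L^1\cap L^b$ along any solution. The dispersive inequality gives
\begin{equation}\label{disp}
|\langle e^{is\Delta}g,g'\rangle_{L^2}|\lesssim\min(s^{-d/b_*},s^{-d/2})\|g\|_{L^1\cap L^b}\|g'\|_{L^1\cap L^b}
\end{equation}
for $s>0$. The right-hand side is integrable against $s\,ds$, because $d/b_*<2<d/2$.

By Duhamel's formula and \eqref{disp}, $e^{-it\Delta}u(t)$ has weak limits $u_\pm\in H$ as $t\to\pm\infty$. We call $u$ \emph{non-radiating} if $u_+=u_-=0$. Equivalently, for one (and then every) $t$,
\begin{equation}\label{duh}
u(t)=-i\int_0^\infty e^{i\sigma\Delta}G(t-\sigma)\,d\sigma=i\int_0^\infty e^{-i\sigma\Delta}G(t+\sigma)\,d\sigma,
\end{equation}
the integrals converging weakly in $H$. Pairing the two expressions gives the double Duhamel identity
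\begin{equation}\label{double}
\|u(t)\|_H^2=-\int_0^\infty\!\!\int_0^\infty\langle e^{i(\sigma+\sigma')\Delta}G(t-\sigma),G(t+\sigma')\rangle_H\,d\sigma d\sigma',
\end{equation}
which converges absolutely by \eqref{disp}. A solution which is \emph{almost periodic}, meaning that its orbit is precompact in $H$, is non-radiating. The next proposition contains the converse.

\begin{proposition}[Attractor]\label{attr-prop}
Let $\mathcal V$ be a bounded set of real Schwartz functions.
\begin{itemize}
\item[(i)] The values of all non-radiating solutions with $V\in\mathcal V$ form a precompact subset of $H^m(\R^d)$ for every $m$.
\item[(ii)] If $u$ is any solution with $V\in\mathcal V$ and $t_n\to+\infty$, then a subsequence of $u(t_n)-e^{it_n\Delta}u_+$ converges in $H$ to the initial datum of a non-radiating solution.
\end{itemize}
\end{proposition}

The potentials \eqref{V-def} with $L\ge1$ form a bounded set of Schwartz functions. Theorem \ref{main-thm} therefore reduces to the following statement.

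\begin{theorem}[Liouville theorem]\label{liouville-thm}
If $L_0$ is large enough and $V$ is as in \eqref{V-def}, then every non-radiating solution of \eqref{nls} has the form $e^{i\omega t}Q(x)$ with $\omega\geq0$.
\end{theorem}

Indeed, $K_V$ is then the set of non-radiating data. It is precompact by (i), closed because \eqref{duh} passes to limits, and attracting by (ii). The mass and energy identities follow because $e^{it\Delta}u_+$ tends to zero weakly in $H$ and strongly in $L^{p+1}$.

We prove Proposition \ref{attr-prop} in three lemmas.

\begin{lemma}[Compactness]\label{compact-lem}
Part (ii) holds. Also, if $u_n$ are non-radiating solutions with potentials $V_n\in\mathcal V$ and $u_n(0)$ is bounded in $H$, then $u_n(0)$ has a convergent subsequence in $H$.
\end{lemma}

\begin{proof}
We first show that a non-radiating solution $w$ with $V=0$ vanishes. The pressure $P(s):=sf(s)-\int_0^sf$ is non-negative, so the interaction Morawetz inequality \cite{ckstt}, \cite{tvz} gives
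$$\int_\R\int_{\R^d}\int_{\R^d}\frac{|w(t,x)|^2|w(t,y)|^2}{|x-y|^3}\,dxdydt<\infty.$$
For a bump function $\psi\geq 0$, the quantity $\sup_y\int\psi(x-y)|w(t,x)|^2dx$ is thus square integrable in $t$. It is also Lipschitz, so it tends to zero as $t\to-\infty$. By Lions' lemma \cite{lions}, so does $\|w(t)\|_{r_0}$. Then \eqref{Fprime}, \eqref{double} and dominated convergence give $\|w(t)\|_H\to0$, and $w=0$ by conservation of mass.

We treat the two claims together. For the second put $v_n:=u_n(0)$. For (ii) put $V_n:=V$, $u_n:=u(\cdot+t_n)$ and $v_n:=u(t_n)-e^{it_n\Delta}u_+$, so that
\begin{equation}\label{vn}
v_n=e^{it_n\Delta}(u(0)-u_+)-i\int_0^{t_n}e^{i\sigma\Delta}G_n(-\sigma)\,d\sigma=i\int_0^\infty e^{-i\sigma\Delta}G_n(\sigma)\,d\sigma.
\end{equation}
Given $x_n\in\R^d$, a subsequence of $u_n(t,\cdot+x_n)$ converges weakly in $H$, for every $t$, to a solution with potential $\lim V_n(\cdot+x_n)$. This solution is non-radiating, because the part $\sigma>T$ of each Duhamel integral is $O(T^{1-d/2})$ in $L^\infty$, and the free waves tend to zero in $L^{r_0}$. If $|x_n|\to\infty$, it therefore vanishes. Let $w$ be a limit with $x_n=0$. By Lions' lemma, $u_n(t)\to w(t)$ in $L^{r_0}$ for each $t$ along the subsequence. Also $v_n\rightharpoonup w(0)$.

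Up to $o(1)$, the quantity $\|v_n\|_H^2$ is the right-hand side of \eqref{double} for $G_n$ at $t=0$, with $\sigma$ restricted to $[0,t_n]$ in case (ii). Indeed, the first term of \eqref{vn} contributes $\langle u(0)-u_+,e^{-it_n\Delta}u(t_n)-u_+\rangle_H=o(1)$. By \eqref{Fprime}, $G_n(t)$ and $\nabla G_n(t)$ are sums of products $A_nz_n$, where $A_n$ converges strongly and $z_n$ weakly in $L^2$. The operator $Ae^{is\Delta}A'$ has Hilbert--Schmidt norm $O(s^{-d/2}\|A\|_2\|A'\|_2)$. Hence the integrand in \eqref{double} converges pointwise to that for $w$. By dominated convergence $\|v_n\|_H\to\|w(0)\|_H$, so $v_n$ converges strongly. (Upgrading weak convergence through a norm identity is a familiar device for dissipative equations; cf.\ \cite{ball}.)
\end{proof}

\begin{lemma}[Universal bound]\label{bound-lem}
Non-radiating solutions with $V\in\mathcal V$ obey $\|u(t)\|_H\lesssim_{\mathcal V}1$.
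\end{lemma}

\begin{proof}
We use the weights $|x|^2$ and $|x|^4$ from \cite{tao-global}, but average in time before removing their truncation. By Lemma \ref{compact-lem} the orbit closure of $u$ is compact, so it carries an invariant probability measure. Let $\mathbf E$ denote the corresponding average. For smooth $a$ whose derivatives of positive order are bounded, the virial identity for $\partial_t\int\nabla a\cdot\Im(\overline u\nabla u)$ gives
$$\mathbf E\int_{\R^d}2\operatorname{Hess}(a)(\nabla u,\overline{\nabla u})+P(|u|^2)\Delta a-\tfrac12|u|^2\Delta\Delta a-(\nabla a\cdot\nabla V)|u|^2\,dx=0.$$
For $k=2,4$ take $a(x)=R^ka_k(x/R)$, where $a_k$ is smooth and convex, equals $|x|^k$ on the unit ball, and is affine in $|x|$ for large $x$. Let $R\to\infty$, using Fatou's lemma on the first two terms and dominated convergence on the others. With $I:=\mathbf E\int(1+|x|)^{-2d}|u|^2$ we obtain
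$$\mathbf E\int|\nabla u|^2+P(|u|^2)\lesssim_{\mathcal V}I,\qquad \mathbf E\int24|x\cdot\nabla u|^2-4d(d+2)|u|^2\le C_{\mathcal V}I.$$
By \eqref{f-large}, $P(s)/s\to\infty$ as $s\to\infty$. The first inequality thus gives $I=O_{\mathcal V}(1)$ and $\mathbf E\|\nabla u\|_2^2=O_{\mathcal V}(1)$. The second, with Hardy's inequality $\|x\cdot\nabla u\|_2\ge\frac d2\|u\|_2$, gives $2d(d-4)\M(u)=O_{\mathcal V}(1)$. So some point of the orbit closure has norm $O_{\mathcal V}(1)$, and the conservation laws finish the proof.
\end{proof}

\begin{lemma}[Smoothness]\label{smooth-lem}
Non-radiating solutions with $V\in\mathcal V$ obey $\|u(t)\|_{H^m}\lesssim_{\mathcal V,m}1$ for every $m$.
\end{lemma}

\begin{proof}
All norms below include a supremum in $t$. Suppose that $w\in L^\infty_tL^2_x$ obeys both formulae in \eqref{duh} with $G$ replaced by $Aw+g$, where $A(t)$ is a real-linear multiplier ranging over a fixed compact subset of $L^2\cap L^{b_*}$. We claim that
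\begin{equation}\label{apriori}
\|w\|_2\lesssim\|w\|_{H^{-d}}+\|g\|_{L^1\cap L^b}.
\end{equation}
Use the $L^2$ version of \eqref{double}. The terms involving $g$ are handled by \eqref{disp}. In the remaining term, the regions where $\sigma+\sigma'$ is very small or very large contribute at most $\frac14\|w\|_2^2$. Elsewhere the operators $Ae^{is\Delta}A'$ form a compact family of compact operators, so they contribute at most $\frac14\|w\|_2^2+C\|w\|_{H^{-d}}^2$. This proves \eqref{apriori}.

We apply \eqref{apriori} to difference quotients. The multiplier is then $V$ plus an average of $F'$ over convex combinations of two values of $u$, and the previous two lemmas supply the compactness. We also use the following consequence of iterating $(1-\Delta)^{-1}$: if $z\in L^2$, $\Delta z=Az+g$, $A\in L^{b_*}$ and $g\in L^2\cap L^c$ with $c\geq2$, then
\begin{equation}\label{elliptic}
z\in L^{c'}\quad\hbox{whenever }2\le c'\le\infty\hbox{ and }\tfrac1{c'}>\tfrac1c-\tfrac2d,
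\end{equation}
with the corresponding bound.

Let $w$ be a difference quotient of $u$ in time. Then $g=0$, and \eqref{apriori} gives $\|w\|_2\lesssim1$. Define $r$ by $1-\frac2r=\frac1{b_*}$, so that $r$ is slightly less than $\frac{2d}{d-2}$. Split the first integral in \eqref{duh} at a small $\sigma_0$. The part $\sigma<\sigma_0$ has $L^r$ norm $O(\sigma_0^{1-d/2b_*}\|w\|_r)$. The rest equals $e^{i\sigma_0\Delta}w(t-\sigma_0)$, and is bounded in $L^2$ by unitarity and in $L^\infty$ by the dispersive inequality. Hence $u_t$ is bounded in $L^2\cap L^r$.

If $d=5$, then \eqref{elliptic} bounds $u$ in $L^\infty$. If $d=6,7$, then $F''$ is bounded and $r/2>b$. For a difference quotient of $u_t$ in time, $g$ is then bounded in $L^1\cap L^{r/2}$, so $u_{tt}$ is bounded in $L^2$. By \eqref{elliptic}, $u_t$ is bounded in $L^c$ for some $c>d/2$, and again $u$ is bounded in $L^\infty$. In all cases the equation now bounds $u$ in $H^2$.

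Finally, suppose that $u$ is bounded in $L^\infty\cap H^k$ with $k\ge2$, and let $w$ be a spatial difference quotient of $\nabla^ku$. By the Gagliardo--Nirenberg inequality, $\nabla^ju$ is bounded in $L^2\cap L^{2k/j}$ for $1\le j\le k$. So $g$ is bounded in $L^1\cap L^{2k/(k+1)}$. Since $\frac{2k}{k+1}\ge\frac43>b$, \eqref{apriori} bounds $u$ in $H^{k+1}$.
\end{proof}

Proposition \ref{attr-prop} follows from the three lemmas by interpolation. For the rest of the paper $V$ is as in \eqref{V-def} and $u$ is non-radiating. All space-time derivatives of $u$ are then bounded.

\section{Expansion in chirps}\label{chirp-sec}

We use the modulation norms
$$\|g\|_{M^r}:=\int_{\R^d}\|\psi(-i\nabla-\xi)g\|_r\,d\xi,$$
where $\psi$ is a real even bump function of integral one, and set $X:=M^4$, $Y:=M^{4/3}$. These norms are invariant under translation, conjugation and modulation (multiplication by $e^{i\xi\cdot x}$). The following standard facts come from Bernstein's inequality; see e.g.\ \cite{wang}. One has $W^{2d,r}\subset M^r\subset L^r\cap L^\infty$, the spaces $M^r$ increase with $r$, and $e^{i\sigma\Delta}$ is an isometry of $M^2$. Moreover
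\begin{equation}\label{XY}
\|e^{i\sigma\Delta}g\|_X\lesssim(1+|\sigma|)^{-d/4}\|g\|_Y,\qquad\|g_1\cdots g_n\|_Y\le C^n\prod_j\|g_j\|_X\quad(n\ge3).
\end{equation}
Let $\ell\ge1$ be a large radius, and define
$$k(\sigma):=(1+\sigma)^{-d/4}+\ell^{-1}(1+\sigma/\ell)^{-d/4},\qquad\|g\|_Z:=\sup_{\sigma>0}\frac{\|e^{i\sigma\Delta}g\|_X}{k(\sigma)}.$$
Uniformly in $\ell$, we have
\begin{equation}\label{k-int}
\int_0^\infty(1+\sigma/\ell)^{1/8}k(\sigma)\,d\sigma\lesssim1
\end{equation}
and
\begin{equation}\label{Z-bound}
\|g\|_Z\lesssim\min\big(\|g\|_Y,\ \ell\|g\|_{M^2}+\ell^{1-d/4}\|g\|_Y\big).
\end{equation}
By Galilean invariance, the $Z$ norm is also invariant under modulation. This is useful because
\begin{equation}\label{poisson}
e^{-c|s|}=\int_\R e^{i\xi s}\frac{c\,d\xi}{\pi(c^2+\xi^2)}\qquad(c>0)
\end{equation}
is an average of modulations.

Let $\chi(x)=\chi_1(x/\ell)$ be a smooth cutoff equal to $1$ for $|x|\le\ell$ and to $0$ for $|x|\ge2\ell$. Take $\ell$, and then $L_0$, so large that $V_0$ is supported in $|x|\le\ell$ and the translated horn in $x_1>2\ell$. Then $U:=(1-\chi)u$ solves $iU_t+\Delta U=F(U)+S$, where
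$$S:=-2\nabla\chi\cdot\nabla u-(\Delta\chi)u+\big[(1-\chi)F(u)-F(U)\big]+\eps W(\cdot-Le_1)u.$$
The source $S$ is supported in the convex hull $D$ of the ball $|x|\le2\ell$ and the support of the translated horn.

Let $\eps_0>0$ be a small constant depending only on $d,F$. We may choose $\ell$ and $L_0$, independently of $u$ and $V_0\in\mathcal B$, so that
\begin{equation}\label{small}
\sup_t\big(\|U(t)\|_X+\|S(t)\|_Z+\|\overline{S(t)}\|_Z\big)\le\eps_0.
\end{equation}
Indeed, by Proposition \ref{attr-prop}(i), every $H^m$ norm of $u$ on $|x|\ge\ell/2$ is $o(1)$ as $\ell\to\infty$, uniformly. The first two terms of $S$ are therefore $o(\ell^{-1})$ in $M^2$ and, by H\"older's inequality, $o(\ell^{d/4-1})$ in $Y$. The bracket is $o(1)$ in $Y$, since $F$ vanishes to third order at zero. The last term is $O(|\eps|)$ in $Y$. Now use \eqref{Z-bound}. This fixes $\ell$ and $L_0$.

The orbit of $U$ is precompact, so $U$ obeys \eqref{duh} with $G$ replaced by $F(U)+S$. Write $U^+:=U$, $U^-:=\overline U$, and similarly $S^\pm$. Let $\sum_{n\ge1}c_ns^n$ be the Taylor series of $f$. The first formula in \eqref{duh} and the conjugate of the second become
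\begin{equation}\label{system}
U^\pm(t)=-i\int_0^\infty e^{i\sigma\Delta}\Big[S^\pm+\sum_{n\ge1}c_n(U^\pm)^{n+1}(U^\mp)^n\Big](t\mp\sigma)\,d\sigma.
\end{equation}
Only propagators $e^{i\sigma\Delta}$ with $\sigma>0$ appear here. By \eqref{XY} and \eqref{k-int}, the system \eqref{system} has a unique small solution in $L^\infty_tX$ for any pair of sources of size at most $2\eps_0$ in $L^\infty_tZ$. For our sources this solution is $(U,\overline U)$, by \eqref{small}. For other sources the two components need not be conjugate.

Iterating \eqref{system} expresses the bracket as a sum over rooted planar trees in which every internal vertex has at least three children. Each edge $\mathsf e$ carries a variable $\sigma_{\mathsf e}>0$. Let $\iota$ denote a tree together with its edge variables. The corresponding \emph{term} $\Gamma_\iota(t)$ is formed by placing a time translate of $S^+$ or $S^-$ at each leaf, applying $e^{i\sigma_{\mathsf e}\Delta}$ along each edge, and multiplying at each internal vertex. Thus
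\begin{equation}\label{expansion}
S+F(U)=\int\Gamma_\iota\,d\iota,
\end{equation}
where $\int d\iota$ sums over trees and integrates the edge variables, with a coefficient $O(C^N)$ for a tree with $N$ leaves. The tree with one vertex gives $S$. For the others, with leaves $S_1,\dots,S_N$, \eqref{XY} gives
\begin{equation}\label{tree}
\|\Gamma_\iota(t)\|_Y\le C^N\prod_{\mathsf e}k(\sigma_{\mathsf e})\prod_{j=1}^N\|S_j\|_Z.
\end{equation}
There are $O(C^N)$ trees with $N$ leaves, each with at most $2N$ edges. Hence the expansion converges absolutely, being dominated by $\sum_N(C\eps_0)^N$. The same is true of the expansions of $U^\pm$ in $X$.

\begin{lemma}[Centres stay in the convex hull]\label{centre-lem}
Suppose the sources are supported in a compact convex set $D$. For each $\iota$ there is $s_\iota\ge0$ such that $\nu_\iota(t):=e^{-is_\iota\Delta}\Gamma_\iota(t)$ is supported in $D$. There are also weights $\theta_1,\dots,\theta_N>0$ of sum $1$, depending only on $\iota$, with two properties.
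\begin{itemize}
\item[(i)] For any $\zeta\in\C^d$, multiplying each leaf $S_j$ by $e^{\theta_j\zeta\cdot x}$ has the effect of multiplying $\nu_\iota$ by $e^{\zeta\cdot x}$.
\item[(ii)] If $N\ge3$ and $\theta_j\ge\frac12$, then the variable $\sigma_j$ on the edge at the $j^{th}$ leaf obeys $\sigma_j\le2(1-\theta_j)\sum_{\mathsf e}\sigma_{\mathsf e}$.
\end{itemize}
\end{lemma}

\begin{proof}
We induct on the tree. A leaf has $s=0$, and an edge adds $\sigma_{\mathsf e}$ to $s$. At an internal vertex we have a product $\prod_ie^{is_i\Delta}\nu_i$ with all $s_i>0$. Put $\frac1s:=\sum_i\frac1{s_i}$ and $y:=\sum_i\frac s{s_i}y_i$. Then
$$\sum_i\frac{|x-y_i|^2}{s_i}-\frac{|x-y|^2}s$$
is independent of $x$. By the formula for the fundamental solution, the product equals $e^{is\Delta}\nu$, where $\nu$ is the push-forward under $(y_i)\mapsto y$ of $\bigotimes_i\nu_i$ times a function of the $s_i,y_i$ alone. Since $y$ is a convex combination of the $y_i$, $\nu$ is supported in $D$.

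Let $\theta_j$ be the product of the ratios $s/s_i$ along the path from the $j^{th}$ leaf to the root. Then (i) follows by induction. If $s'$ is the parameter $s_i$ of a sibling of that leaf, then $\theta_j\le s'/(s'+\sigma_j)$ and $s'\le\sum_{\mathsf e}\sigma_{\mathsf e}$. This gives (ii).
\end{proof}

\begin{lemma}[Holomorphic extension]\label{holo-lem}
Let $e$ be a unit vector. Suppose that sources of size at most $2\eps_0$ are supported in a compact subset of $\{x\cdot e\le h\}$. Then $z\mapsto U^\pm(t,x+ze)$ extends continuously to the quadrant
$$\Re z\ge h-x\cdot e,\qquad\Im z\ge0,$$
holomorphically in its interior, with bound $O(\eps_0)$. In the supremum norm, the extensions depend in a Lipschitz manner on such sources in $L^\infty_tZ$.
\end{lemma}

\begin{proof}
Each term in the expansion of $U^\pm$ is an entire function $g=e^{is\Delta}\nu$, with $s>0$ and $\nu$ supported in $\{y\cdot e\le h\}$. For real $x$ with $x\cdot e\ge h$ and $\beta>0$,
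$$g(x+i\beta e)=e^{-i\beta^2/4s}\,e^{is\Delta}\big[e^{-\beta|x\cdot e-y\cdot e|/2s}\nu(y)\big](x).$$
Modulating $\nu$ only translates and modulates $g$. So \eqref{poisson} gives $|g(x+i\beta e)|\le\|g\|_\infty\lesssim\|g\|_X$. Now sum the expansion. For the Lipschitz bound, change one leaf at a time.
\end{proof}

\begin{corollary}\label{holo-cor}
If $D\subset\{x\cdot e\le h\}$, then $z\mapsto u(t,x+ze)$ extends holomorphically to the half-plane $\Re z>h-x\cdot e$, with modulus at most $1$. In particular $u(t)$ is real analytic on the connected set $\R^d\setminus D$.
\end{corollary}

\begin{proof}
Use $U^+$ in the upper quadrant and the reflection of $U^-$ in the lower one. They agree on the real axis, so Morera's theorem applies. Near a point outside $D$, Cauchy's estimates give $|(e\cdot\nabla)^nu|\le C^nn!$ for all $e$ in an open cap. The supremum over the sphere of a homogeneous polynomial of degree $n$ is at most $C^n$ times its supremum over the cap. Analyticity follows.
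\end{proof}

Next we express the absence of radiation in terms of the \emph{equivalent source}
$$\mathcal S(t):=\int\nu_\iota(t+s_\iota)\,d\iota,$$
which is supported in $D$ and, by \eqref{tree}, bounded in $L^2$.

\begin{lemma}[Orthogonality]\label{orth-lem}
Let $\Psi_\lambda(x)$ be smooth on $(0,\infty)\times\R^d$, vanish for $\lambda$ outside a compact subset of $(0,\infty)$, and satisfy $(\Delta+\lambda)\Psi_\lambda=0$. No growth condition in $x$ is imposed. Then $\Psi(t,x):=\int e^{i\lambda t}\Psi_\lambda(x)\,d\lambda$ obeys $\int_\R\int_{\R^d}\mathcal S\Psi\,dxdt=0$.
\end{lemma}

\begin{proof}
Let $\phi$ be a Schwartz function. Subtracting the two Duhamel formulae for $U(0)$ gives $\iint(S+F(U))e^{-it\Delta}\phi\,dxdt=0$. Insert \eqref{expansion}, move $e^{is_\iota\Delta}$ onto $\phi$, and shift $t$ by $s_\iota$; Fubini's theorem applies by \eqref{XY} and \eqref{tree}. This gives the claim for $\Psi=e^{-it\Delta}\phi$. In particular it holds when
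$$\Psi_\lambda(x)=c(\lambda)\int_{S^{d-1}}e^{i\sqrt\lambda\,\vartheta\cdot x}\mathcal Y(\vartheta)\,d\vartheta,$$
with $c\in C_0^\infty((0,\infty))$ and $\mathcal Y$ a spherical harmonic. The spherical harmonic expansion of a general $\Psi_\lambda$ consists of terms of this form. It converges in $L^2_{\mathrm{loc}}$ together with two $\lambda$-derivatives, so the corresponding series for $\Psi$ converges in $L^1_tL^2_x(\R\times D)$.
\end{proof}

\section{Absence of positive energies}\label{horn-sec}

From now on constants may depend on $u$, $V$ and $\ell$, except for those raised to the power $N$, which depend only on $d$ and $F$. The goal of this section is the following.

\begin{proposition}\label{hardy-prop}
For every $x\notin D$, the spectrum of $u(\cdot,x)$ lies in $[0,\infty)$.
\end{proposition}

In this section we translate the tip of the horn to the origin. After shrinking $y_0$, we have $S=\eps Wu$ for $x_1>-y_0$. Fix $h\in C_0^\infty((0,\infty))$, and put
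$$g(t):=\int h(\lambda)e^{i\lambda t}\,d\lambda,\qquad u_h(x):=\int_\R g(t)u(t,x)\,dt.$$
We must show that the smooth function $u_h$ vanishes outside $D$.

Let $a>0$ be small, and set
$$\Phi(y):=e^{1/y},\qquad\tau:=-\Phi'(a)=a^{-2}e^{1/a},\qquad\Lambda:=\Phi(a)+\tau a=(a+a^2)\tau.$$
Thus $\Lambda$ is the minimum of the convex function $\Phi(y)+\tau y$, attained at $y=a$. Using a smooth cutoff in $x_1/a$, split $S=S_{\inn,a}+S_{\out,a}$, with the first piece supported in $x_1\le-2a$ and the second in $x_1\ge-3a$. Each derivative of $W$ at $x_1=-y$ is $O(e^{C/y-\Phi(y)})$, so
\begin{equation}\label{out-small}
\sup_t\|S^\pm_{\out,a}(t)\|_Z\lesssim\exp(-e^{1/4a}).
\end{equation}

\begin{lemma}[Vanishing at the tip]\label{tip-lem}
All derivatives of $u_h$ vanish at the origin.
\end{lemma}

\begin{proof}
Choose $\eta\in\R^{d-1}$ with $|\eta|=\tau$, orthogonal to $\gamma'(a)$ and $\gamma''(a)$, and let $\zeta:=(\tau,i\eta)$. We apply Lemma \ref{orth-lem} with
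$$\Psi_\lambda(x):=h(\lambda)\exp\big(\sqrt{\tau^2-\lambda}\,x_1+i\eta\cdot x'\big).$$
Then $\Psi=e^{\zeta\cdot x}A(t,x)$, where $A-g$ and all its $x$-derivatives are $O(\tau^{-1}(1+t^2)^{-1})$ for bounded $x$. We measure all contributions against
$$\mu:=\int_{x_1>-y_0}e^{\tau x_1}W(x)\,dx.$$
Integrating only over $|x_1+a|\le1/\tau$ shows that
\begin{equation}\label{mu}
\mu\ge\tau^{-C}e^{-\Lambda}.
\end{equation}
In particular $\|e^{\tau x_1}S(t)\|_1\lesssim\mu$.

\emph{The linear term.} We have $\Phi''(y)\ge\tau/2$ when $|y-a|\le\tau^{-2/5}$. By convexity, $\Phi(y)+\tau y\ge\Lambda+\tau^{1/5}/4$ for all other $y$. By \eqref{mu}, the region $|x_1+a|>\tau^{-2/5}$ therefore contributes $O(\mu/\tau)$. On the rest of the support of $W$, the point $x$ is within $O(\tau^{-2/5})$ of $(-a,\gamma(a))$. The choice of $\eta$ also gives
$$|\eta\cdot(x'-\gamma(a))|\lesssim\tau\big(a^{-2}\tau^{-6/5}+e^{-2/a}\big)\lesssim\tau^{-1/6}$$
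there. Since $W\ge0$ near the tip, we conclude that
\begin{equation}\label{linear}
\iint S\Psi\,dxdt=\eps\mu e^{i\eta\cdot\gamma(a)}\big(u_h(-a,\gamma(a))+O(\tau^{-1/6})\big).
\end{equation}

\emph{Weighted leaves.} Put $\delta:=\tau^{-1/8}$. We claim that for small $a$,
\begin{equation}\label{leaf}
\|e^{\theta\zeta\cdot x}S^\pm(t)\|_Z\le3\eps_0\,e^{-\theta(\Lambda+\tau^{1/10})}\qquad\hbox{for }0\le\theta\le1-\delta.
\end{equation}
By modulation invariance we may replace $\zeta\cdot x$ with $\tau x_1$. On the support of $S_{\inn,a}$ we have $e^{\theta\tau x_1}=e^{-2a\theta\tau}e^{-\theta\tau|x_1+2a|}$. By \eqref{poisson}, \eqref{small} and \eqref{out-small}, this piece contributes at most $2\eps_0e^{-2a\theta\tau}$, and $2a\tau\ge\Lambda+\tau^{1/10}$.

For the outer piece it suffices to bound $2d$ derivatives. At $x_1=-y$ these are $O(\tau^Ce^{C/y-\Phi(y)-\theta\tau y})$. If $y\le a/2$, then $\Phi(y)\ge\tau^{3/2}$, and the bound is $O(e^{-\Lambda-\tau})$. If $a/2\le y\le3a$, then $e^{C/y}\le\tau^{2C}$ and
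$$\Phi(y)+\theta\tau y\ge\theta\Lambda+(1-\theta)\Phi(3a)\ge\theta\Lambda+\tau^{1/8},$$
because $\Phi(3a)\ge\tau^{1/4}$. This proves \eqref{leaf}.

\emph{The nonlinear terms.} Consider a term with $N\ge3$ leaves. Let $\Gamma_\iota^\zeta$ be obtained from $\Gamma_\iota$ by weighting the leaves as in Lemma \ref{centre-lem}(i), and let $\chi_D\in C_0^\infty$ equal $1$ on $D$. Then
\begin{equation}\label{pair}
\int\nu_\iota(t+s_\iota)\Psi(t)\,dx=\int\Gamma_\iota^\zeta(t+s_\iota)\,e^{-is_\iota\Delta}[\chi_DA(t)]\,dx.
\end{equation}
The last factor is $O((1+t^2)^{-1})$ in $M^2$, and hence in $X$. If all $\theta_j\le1-\delta$, we use \eqref{tree} and \eqref{leaf}. Since $\sum\theta_j=1$, these terms contribute $O(e^{-\Lambda-\tau^{1/10}})=O(\mu/\tau)$ in total.

Suppose instead that $\theta_j>1-\delta$ for some $j$. We estimate this leaf in $L^1$, by transposing the propagators on the path from the root to it. At each vertex of the path, the current test function is multiplied by at least two other functions in $X$. By \eqref{XY} the product lies in $Y$, and the next propagator returns it to $X$ with a factor $O(k(\sigma_{\mathsf e}))$. At the leaf we use $X\subset L^\infty$. By H\"older's inequality, $\|e^{\theta_j\tau x_1}S\|_1\lesssim\mu^{\theta_j}$. The other leaves obey \eqref{leaf}. Hence \eqref{pair} is
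$$\lesssim(1+t^2)^{-1}C^N\eps_0^{N-1}\mu^{\theta_j}e^{-(1-\theta_j)\Lambda}\prod_{\mathsf e}k(\sigma_{\mathsf e}).$$
By \eqref{mu}, $\mu^{\theta_j}e^{-(1-\theta_j)\Lambda}\le\tau^{C\delta}\mu\lesssim\mu$.

The gain comes from the edge variables. By Lemma \ref{centre-lem}(ii), either $\sigma_j\le2\delta^{1/2}$ or $\sum_{\mathsf e}\sigma_{\mathsf e}\ge\delta^{-1/2}$. In the latter case $\prod_{\mathsf e}(1+\sigma_{\mathsf e}/\ell)^{1/8}\ge\ell^{-1/8}\delta^{-1/16}$. Using $k\le2$ and \eqref{k-int}, the integral of $\prod_{\mathsf e}k(\sigma_{\mathsf e})$ over these two regions is $O(C^N\delta^{1/16})$. Summing over $j$ and over all trees gives $O(\tau^{-1/128}\mu)$.

\emph{Conclusion.} By Lemma \ref{orth-lem} the contributions sum to zero. Dividing \eqref{linear} by $\eps\mu$, we obtain
$$|u_h(-a,a^{\alpha_2},\dots,a^{\alpha_d})|\lesssim\tau^{-1/128}\le e^{-1/128a},$$
which decays faster than any power of $a$. By the rational independence in Definition \ref{horn-def}, distinct monomials restrict to distinct powers of $a$ on this curve. So every Taylor coefficient of $u_h$ vanishes.
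\end{proof}

We do not know that $u_h$ is analytic at the tip. However, the horn is so flat that $u_h$ is quasi-analytic along rays pointing away from it.

\begin{proof}[Proof of Proposition \ref{hardy-prop}]
On the support of $S$ we have $|x'|\lesssim|x_1|$. Hence $x\cdot e\le x_1/2$ there, for every unit vector $e$ close to $e_1$. Fix such an $e$. By Corollary \ref{holo-cor}, $\phi(z):=u_h(ze)$ is holomorphic for $\Re z>0$.

Let $a_j:=2^{-j}$ and $\delta_j:=\exp(-e^{1/4a_j})$ for $j\ge j_0$, with $j_0$ large. Let $U_j^\pm$ solve \eqref{system} with the sources $S^\pm_{\inn,a_j}$, which are supported in $x\cdot e\le-a_j$. Define
$$\phi_j^+(z):=\int g(t)U_j^+(t,ze)\,dt,\qquad\phi_j^-(z):=\int g(t)\overline{U_j^-(t,\overline ze)}\,dt.$$
By Lemma \ref{holo-lem}, $\phi_j^\pm$ is uniformly bounded and continuous in the quadrant $\Re z\ge-a_j$, $\pm\Im z\ge0$, and holomorphic inside. The Lipschitz dependence on the sources and \eqref{out-small} give three further facts:
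\begin{itemize}
\item $\phi_j^\pm-\phi_{j+1}^\pm=O(\delta_j)$ on their common quadrant;
\item $\phi_j^+-\phi_j^-=O(\delta_j)$ on the real axis;
\item $\phi_j^\pm\to\phi$ when $\Re z>0$ and $\pm\Im z\ge0$.
\end{itemize}

Apply Cauchy's formula to $\phi_j^\pm$ on the rectangles $[-a_j,-a_{j+1}]\times\pm[0,1]$ for $j_0\le j<J$, and to $\phi_J^\pm$ on $[-a_J,2]\times\pm[0,1]$. Add the results, differentiate $n$ times at a non-real point close to $(0,1]$, and let $J\to\infty$. What remains is an integral over the outer boundary and, for each $j$, jumps of size $O(\delta_j)$ on segments lying in $\Re z\le-a_{j+1}$. Letting the point approach $(0,1]$, we find
$$\sup_{0<z\le1}|\phi^{(n)}(z)|\lesssim n!\Big(C^n+\sum_j\delta_j2^{(j+1)(n+1)}\Big)\le(C'n\log n)^n\qquad(n\ge2).$$
Here we used $\sup_{s>0}s^n\exp(-e^s)\le(C\log n)^n$. Since $\sum1/(n\log n)$ diverges, the Denjoy--Carleman theorem \cite[Theorem 1.3.8]{hormander} and Lemma \ref{tip-lem} show that $\phi=0$ on $[0,1]$. Varying $e$, we see that $u_h$ vanishes on an open subset of $\R^d\setminus D$, and hence on all of it by analyticity.
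\end{proof}

\section{The modulus is stationary}\label{modulus-sec}

Fix $R$ so that $D\subset\{|x|<R-1\}$, and let $\Omega:=\{|x|>R\}$. On $\Omega$ we have $V=0$, and \eqref{f-small} applies by \eqref{small}. By Proposition \ref{hardy-prop}, for $x\in\Omega$ the function $u(\cdot,x)$ and each of its space-time derivatives extend to bounded holomorphic functions on $\C_+:=\{\Im t>0\}$.

\begin{proposition}\label{modulus-prop}
On $\Omega$, the function $|u(t,x)|$ is independent of $t$.
\end{proposition}

We identify $\C_+$ with the disc, and use the Hardy spaces $\mathcal H^r$ and the Smirnov class $\mathcal N^+\supset\mathcal H^r$; see \cite{garnett}. Recall that a function in $\mathcal N^+$ with bounded boundary values is bounded. We also need a theorem of Caughran \cite{caughran}: if $g$ is holomorphic in the disc and $g'\in\mathcal H^1$, then the singular inner factor of $g$ divides $g'$.

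\begin{proof}
We may assume that $u$ is not identically zero on $\R\times\Omega$. By analyticity, $u(\cdot,x)\not\equiv0$ for almost every $x\in\Omega$. For such $x$ the function
$$N:=(1+|u|^2)^q=1+\frac{iu_t+\Delta u}{c_0u}$$
extends meromorphically to $t\in\C_+$. Let $B_x$ be the Blaschke factor of $u(\cdot,x)$, and let $\Omega'$ be a unit ball far out on the positive $x_1$-axis.

\emph{Step 1. For almost every $x\in\Omega'$, the poles of $N(\cdot,x)$ have order at most two, and $B_xN\in\mathcal N^+$.}

The quotient $u_t/u$ has simple poles. The function $(t+i)^{-2}u$ has bounded derivative in the disc variable, so Caughran's theorem shows that the singular factor of $u$ divides $u_t$. Hence $B_xu_t/u\in\mathcal N^+$.

The Laplacian is a finite linear combination of operators $(e\cdot\nabla)^2$ with $e$ close to $e_1$. Fix such an $e$, and $x\in\Omega'$ with $u(\cdot,x)\not\equiv0$, and put $w(t,z):=u(t,x+ze)$. By Corollary \ref{holo-cor}, $w$ is holomorphic in $|z|<4$ with $|w|\le1$. The identities $u_h=0$ persist for complex $z$, so $w$ extends holomorphically to $\C_+\times\{|z|<4\}$ with the same bound.

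For $z$ outside a countable set, near each zero of $w(\cdot,z)$ the function $w$ is a non-vanishing multiple of $(t-t(z))^k$ with $t(z)$ holomorphic. Thus $w_{zz}/w$ has poles in $t$ of order at most two.

Next let $A(t):=1+\log(1/|w(t,0)|)$. By Jensen's formula and the Borel--Carath\'eodory inequality, $w(t,\cdot)$ has $O(A(t))$ zeros $z_j$ in $|z|<3$, and
$$w_z/w=\sum_j(z-z_j)^{-1}+O(A(t))\qquad(|z|\le2),$$
with a holomorphic error. Consequently
$$\int_{-1}^1|w_{zz}/w|^{1/4}\,dz\lesssim\int_{-1}^1\Big(\sum_j|z-z_j|^{-1/2}+A(t)^{1/2}\Big)dz\lesssim A(t).$$
The means of $A$ over concentric circles approaching the boundary of the disc are bounded. By Fatou's lemma, for almost every $z\in[-1,1]$ the means of $|w_{zz}/w|^{1/4}$ are bounded along a sequence of such circles. The holomorphic function $B_{x+ze}w_{zz}/w$ then lies in $\mathcal H^{1/4}$. Step 1 follows from Fubini's theorem.

\emph{Step 2. For almost every $x\in\Omega'$, $N(\cdot,x)$ has no poles.}

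Let $\mathcal L:=-i\partial_t+\Delta-c_0(N-1)$, so that $\mathcal L\overline u=0$. At real points where $u\ne0$ we have $\overline u=(N^{1/q}-1)/u$. Thus $\mathcal L(N^{1/q}/u)=\mathcal L(1/u)$, which takes the form
\begin{equation}\label{monodromy}
N^{1/q}R_1=R_0,\qquad R_0:=\frac{2(\nabla u\cdot\nabla u-u\Delta u)}{u^3}.
\end{equation}
Here $R_1$ is a rational expression in $u$ and its derivatives. Both $R_0$ and $R_1$ are meromorphic in $\C_+$.

Suppose that $\nabla u\cdot\nabla u=u\Delta u$ on all of $\R\times\Omega$. Then $\log|u(t)|\le0$ is harmonic where it is finite, and tends to $-\infty$ at infinity. The maximum principle gives $\log|u|\le-T+T(R/|x|)^{d-2}$ for every $T>0$. So $u=0$ on $\Omega$, contrary to assumption. By analyticity, it follows that $R_0(\cdot,x)\not\equiv0$ for almost every $x$.

For such $x$, \eqref{monodromy} shows that $J:=R_0/R_1$ is a non-zero meromorphic function with
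$$\frac{J_t}J=\frac1q\frac{N_t}N$$
on a real interval. After clearing denominators, boundary uniqueness extends this identity to $\C_+$. Taking residues at a pole of $N$ of order $j$ gives $j/q\in\Z$. Since $j\in\{1,2\}$ and $2/q\notin\Z$, there are no poles.

\emph{Conclusion.} For almost every $x\in\Omega'$, the function $B_xN$ lies in $\mathcal N^+$ and has bounded boundary values, so it is bounded. By Step 2 it is divisible by $B_x$, so $N$ is bounded and holomorphic. As $N$ is real on the boundary, it is constant. Thus $|u(t,x)|^2=|u(0,x)|^2$ on $\Omega'$, and on $\Omega$ by analyticity.
\end{proof}

\section{A single frequency}\label{phase-sec}

On $\Omega$ we now have $|u|^2=\rho(x)$, and $u$ solves the linear equation
\begin{equation}\label{static}
\Delta u=D_tu+f(\rho)u,
\end{equation}
whose potential is non-negative and independent of time.

We use the following classical fact \cite{ahlfors}. If $g\not\equiv0$ is bounded and holomorphic in $\Re z>0$, it has a finite \emph{rate} $c\ge0$ such that
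\begin{equation}\label{PL}
|g(z)|\le\|g\|_\infty e^{-c\Re z},
\end{equation}
and such that $r^{-1}\log|g(r)|\to-c$ as $r\to\infty$ outside a set of finite logarithmic measure. We give the zero function rate $\infty$.

Let $w$ be either $\rho$ or a convolution in time of $u$ with a finite measure. By Corollary \ref{holo-cor}, $z\mapsto w(t,x+ze)$ is holomorphic and uniformly bounded for $\Re z>R-x\cdot e$. Define
$$\kappa(w):=\sup\{c:\ \sup\nolimits_t|w(t,x)|\lesssim_ce^{-c|x|}\hbox{ on }\Omega\}.$$
By the fact above, $\kappa(w)=\infty$ only if $w=0$ on $\Omega$. Otherwise the supremum is attained, by \eqref{PL}.

\begin{lemma}[Decay is isotropic]\label{iso-lem}
For $c\geq 0$, the set of unit vectors $e$ such that $r\mapsto w(t,re)$ has rate at least $c$ for every $t$ is closed. If it has an interior point, then $\kappa(w)\ge c$.
\end{lemma}

\begin{proof}
The set is closed because the constant in \eqref{PL} is uniform. If $e$ is an interior point, then $w$ has rate at least $c$ on every line in the direction $e$. By \eqref{PL}, $|w|\lesssim e^{-cx\cdot e}$ on the half-space $x\cdot e>R$. So $w$ has rate at least $c\,e\cdot e'$ on every line in a direction $e'$ with $e\cdot e'>0$. Any direction can be reached in $n$ such steps of angle at most $\pi/n$, and $\cos^n(\pi/n)\to1$. Hence the rate is at least $c$ on every line, and \eqref{PL} gives the claim.
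\end{proof}

\begin{lemma}[Rates and frequencies]\label{rate-lem}
Let $w$ be a convolution in time of $u$ with a finite measure, and let $a>0$.
\begin{itemize}
\item[(i)] If $w$ has spectrum in $[a,\infty)$ on $\Omega$, then $\kappa(w)\ge\sqrt a$.
\item[(ii)] If $w$ has spectrum in $[0,a]$ on $\Omega$, $\kappa(w)>\sqrt a$, and $\kappa(u)>0$, then $w=0$ on $\Omega$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $w$ solves \eqref{static}. All its derivatives are bounded, so by interpolation it suffices to prove decay in local $L^2$ norms.

(i) Let $v:=(1-i\delta(t-t_0))^{-1}w$ with $0<\delta<a$. It still has spectrum in $[a,\infty)$, and solves \eqref{static} up to an error of modulus at most $\delta|v|$. By Plancherel's theorem and Kato's inequality, $n(x):=\|v(\cdot,x)\|_{L^2(\R)}$ is a bounded function with $\Delta n\ge(a-\delta)n$. The maximum principle gives $n\lesssim_\delta e^{-\sqrt{a-\delta}|x|}$, uniformly in $t_0$. Let $\delta\to0$.

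(ii) Suppose that $c:=\kappa(w)$ is finite, and put $c':=c+\kappa(u)$. Let $g(t,r)$ be $r^{(d-1)/2}$ times a spherical harmonic coefficient of $w$. Then
$$g_{rr}=(D_t+O(r^{-2}))g+O(e^{-c'r}).$$
By Bernstein's inequality, $\sup_t|D_tg|\le a\sup_t|g|$. Integrating twice from infinity, $n(r):=\sup_t|g(t,r)|$ obeys
$$n(r)\le\int_r^\infty(s-r)(a+O(s^{-2}))n(s)\,ds+O(e^{-c'r}).$$
For large $r$ this integral operator is a contraction for each fixed weight $e^{-c''r}$ with $c''>\sqrt a$. As $n$ already decays at such a rate, iteration gives $n=O(e^{-c'r})$.

The partial sums of the spherical harmonic expansion of $w(t,r\,\cdot)$ are holomorphic $L^2(S^{d-1})$-valued functions on $\Re r>R$ with a common bound. By \eqref{PL} they are $O(e^{-c'r})$ with a common constant. Hence $\kappa(w)\ge c'>c$, a contradiction.
\end{proof}

\begin{proposition}\label{freq-prop}
There is $\omega\ge0$ such that $e^{-i\omega t}u(t,x)$ is independent of $t$ on $\Omega$.
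\end{proposition}

\begin{proof}
We may assume that $\kappa:=\kappa(u)$ is finite. Put $\omega:=\kappa^2$ and $w:=e^{-i\omega t}u$. Then $w$ has spectrum in $[0,\infty)$, by Proposition \ref{hardy-prop} if $\kappa=0$ and by Lemma \ref{rate-lem}(ii) if $\kappa>0$. By Lemma \ref{rate-lem}(i), a piece of $w$ with spectrum in $[\sigma,\infty)$ decays at rate at least $\sqrt{\kappa^2+\sigma}$. We shall use the identity $\overline w=\rho/w$ to replace this concave function of $\sigma$ by its tangent at $\sigma=0$.

Fix $0<T<T'<1/(2\kappa)$, where the last quantity is infinite if $\kappa=0$. Choose $\sigma_0>0$ so small that $\sqrt{\kappa^2+\sigma}\ge\kappa+T'\sigma$ on $[0,\sigma_0]$. Then choose $\sigma_1<\sigma_0$ with $\delta:=T'\sigma_1-T\sigma_0>0$. With a smooth frequency cutoff, split $w=w_0+w_1$, the pieces having spectra in $[0,\sigma_0]$ and $[\sigma_1,\infty)$. Writing $r=|x|$, we have
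\begin{align}
|w_1(t,x)|&\lesssim e^{-(\kappa+T'\sigma_1)r}&&(\Im t\ge0),\label{w1}\\
|w_0(t,x)|&\le e^{-\kappa r+o(r)}&&(|\Im t|\le Tr).\label{w0}
\end{align}
To see \eqref{w0}, divide $w_0$ into finitely many pieces with spectra in short intervals $[\sigma,\sigma+\eta]$. Each is $O(e^{-(\kappa+T'\sigma)r})$ for real $t$, and grows by at most $e^{(\sigma+\eta)Tr}$ in the strip. The length $\eta$ is arbitrary.

Let $w_0^*(t):=\overline{w_0(\overline t)}$. The function $w_0w_0^*-\rho$ has spectrum in $[-\sigma_0,\sigma_0]$, and is $O(e^{-(2\kappa+T'\sigma_1)r})$ for real $t$. It is therefore $O(e^{-(2\kappa+\delta)r})$ in the strip. Adding $w_1w_0^*$ and using \eqref{w1}, \eqref{w0}, we obtain
$$ww_0^*=\rho+O(e^{-(2\kappa+\delta)r})\qquad(0\le\Im t\le Tr).$$
Call $x$ \emph{good} if $\rho(x)\ge e^{-(2\kappa+\delta/2)r}$. At a large good point, $w$ has no zeros in this strip, and $\rho/w$ is a holomorphic extension of $\overline w$ bounded by $2|w_0^*|$. By reflection, $w$ extends to $-Tr\le\Im t\le0$ with bound $e^{-\kappa r+o(r)}$. Let $m$ be smooth and supported in an interval $[a,a']\subset(0,\infty)$. Shifting the contour gives, at large good points,
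$$\sup_{t\in\R}|m(D_t)w(t,x)|\le e^{-(\kappa+aT)r+o(r)}.$$

We have $\kappa(\rho)=2\kappa$. By Lemma \ref{iso-lem} and Baire's theorem, $\rho$ has rate exactly $2\kappa$ on a dense set of rays from the origin. On such a ray, all points are good outside a set of finite logarithmic measure. So $m(D_t)w$ has rate at least $\kappa+aT$ on these rays, and by Lemma \ref{iso-lem},
$$\kappa(m(D_t-\omega)u)\ge\kappa+aT.$$
Let $T\to1/(2\kappa)$. If $\kappa=0$, this gives $m(D_t)w=0$. If $\kappa>0$, then $\kappa+\frac a{2\kappa}>\sqrt{\kappa^2+a'}$ when $a'$ is close to $a$, and $m(D_t)w=0$ by Lemma \ref{rate-lem}(ii). Thus the bounded function $w(\cdot,x)$ has spectrum in $\{0\}$, and is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liouville-thm}]
Fix $s\in\R$, and let
$$v(t,x):=(1-it)^{-1}\big(u(t+s,x)-e^{i\omega s}u(t,x)\big).$$
This function is square integrable on $\R\times\R^d$ together with its derivatives. It vanishes for $|x|>R$ by Proposition \ref{freq-prop}, and it obeys $|(i\partial_t+\Delta)v|\lesssim|v|$. For $\tau>0$ we have the Carleman inequality
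$$\tau\|e^{\tau x_1}v\|_{L^2_{t,x}}\lesssim R\,\|e^{\tau x_1}(i\partial_t+\Delta)v\|_{L^2_{t,x}}.$$
Indeed, after a Fourier transform in $(t,x')$ the conjugated operator factors as $(\partial_1-\tau-\beta)(\partial_1-\tau+\beta)$ with $\Re\beta\ge0$. The first factor is bounded below by $\tau$. The second is bounded below by a multiple of $1/R$ on functions supported in $|x_1|\le R$, by Poincar\'e's inequality.

Taking $\tau$ large gives $v=0$. Hence $u(s)=e^{i\omega s}u(0)$ for every $s$. This proves Theorem \ref{liouville-thm}, and with it Theorem \ref{main-thm}.
\end{proof}

\section{Remarks and possible generalisations}\label{remarks-sec}

The restriction $d\le7$ was used only in Lemma \ref{smooth-lem}. Theorem \ref{main-thm} therefore extends to any dimension $d\ge5$ in which the conclusion of that lemma is available. The restriction $d\ge5$ is more basic, since it makes both \eqref{double} and \eqref{k-int} converge.

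The distance and smallness of the horn serve to ensure \eqref{small}, and to keep the tip at an extreme point of $D$. The universal bound of Lemma \ref{bound-lem} is what allows one compactly supported potential to work at all energies. We obtained $L_0$ by compactness and have not estimated it. Since $\eps$ cancels in Lemma \ref{tip-lem}, the proof gives no rate of convergence, and no information when $\eps=0$.

The hypothesis \eqref{f-small} has two roles. Analyticity at the origin is needed for the expansion in Section \ref{chirp-sec}, and this is why we cannot treat the unmodified power $|u|^{p-1}u$. The particular germ matters only in Section \ref{modulus-sec}. It would be interesting to prove Proposition \ref{modulus-prop} for every non-constant analytic germ.

The limit set of $u(t)-e^{it\Delta}u_+$ is connected. If the bound states with the mass and energy given in Theorem \ref{main-thm} are isolated modulo phase, it follows that
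$$u(t)=e^{it\Delta}u_++e^{i\theta(t)}Q+o_H(1)$$
for a single $Q$ and a real function $\theta$. We do not exclude drift along a continuum of bound states. For the energy-critical wave equation, convergence to a fixed profile can fail \cite{chs}.

Finally, our argument says nothing about spherically symmetric potentials, which have no horn. We do not know whether the Liouville theorem holds for every $V\in C_0^\infty(\R^d)$. If some well does support a breather, then Theorem \ref{liouville-thm} shows that adding a sufficiently small and distant horn leaves no breather of any size.

\end{document}
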